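\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\allowdisplaybreaks

\begin{document}
\title[Rational points near hypersurfaces]{Rational points very close to hypersurfaces other than quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the rational points of denominator $q\leq Q$ within $\delta/q$ of a curved hypersurface in $\R^n$, $n\geq4$. For every analytic hypersurface which is not a quadric, we show that the expected asymptotic formula holds even when $\delta$ is smaller than $1/Q$ by a power of $Q$. We give applications to small values of real forms and to the Hausdorff dimension of well approximable points.
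\end{abstract}
\maketitle

\section{Introduction}

Much of Diophantine approximation on manifolds rests on counting the rational points that lie near a manifold. Here we study this question for hypersurfaces. Let $f$ be a smooth real function on an open set $U\subset\R^{n-1}$ whose Hessian $\nabla^2f$ is everywhere non-singular, and let $w\in C_c^\infty(U)$. Writing $\|\cdot\|$ for the distance to the nearest integer, we put
\[
N_w(Q,\delta)=\sum_{1\leq q\leq Q}\ \sum_{\substack{\ba\in\Z^{n-1}\\ \|qf(\ba/q)\|<\delta}}w\Big(\frac{\ba}{q}\Big)
\]
for $0<\delta<1/2$. A volume calculation predicts that
\begin{equation}\label{heur}
N_w(Q,\delta)\sim\frac{2\widehat w(0)}{n}\delta Q^n,\qquad\text{where }\widehat w(0)=\int w(x)dx.
\end{equation}

For planar curves, upper bounds of nearly this size were found by Huxley [\textbf{\ref{Hux}}] and by Vaughan and Velani [\textbf{\ref{VV}}]. Lower bounds of the right order for $\delta\gg1/Q$ are due to Beresnevich, Dickinson and Velani [\textbf{\ref{BDV}}] for curves, and to Beresnevich [\textbf{\ref{B}}] for analytic hypersurfaces. Huang [\textbf{\ref{H}}; Theorem 2] then established \eqref{heur} for $\delta>Q^{-1+\varepsilon}$. When $n\geq4$ his result is
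\begin{equation}\label{huang}
N_w(Q,\delta)=\frac{2\widehat w(0)}{n}\delta Q^n+O\big(Q^{n-1}(\log Q)^{O(1)}\big).
\end{equation}

The threshold $1/Q$ cannot be lowered in general. A rational point of denominator $q$ is either on the unit sphere or at distance $\gg q^{-2}$ from it. So for the sphere $N_w(Q,\delta)$ does not depend on $\delta$ once $\delta Q$ is small. This obstruction is peculiar to equations of degree two, which leads to the following question.

\begin{problem}\label{prob}
Suppose that the graph of $f$ is analytic, connected and not contained in a quadric. Does \eqref{heur} hold for $\delta\geq Q^{-1-\kappa}$ with some $\kappa>0$?
\end{problem}

The closest work known to us is a preprint of Smith [\textbf{\ref{S}}], which we describe from memory and do not use. For hypersurfaces other than rational quadrics, it gives a lower bound of the expected order when $\delta Q$ is an arbitrarily small constant. It depends on Ratner's theorems, which provide no rate.

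In this paper we answer Problem \ref{prob} affirmatively for every $n\geq4$. As a by-product, we show that the Jarn\'ik--Besicovitch formula on these hypersurfaces continues past the exponent $1$.

\section{Statements of results}

From now on $n\geq4$, and we write $m=n-1$ and $d=n+1$. We assume that $f\in C^\infty(U)$, that $\det\nabla^2f\ne0$ on $U$, and that the graph of $f$ is \emph{nowhere quadric}. By this we mean that if $P$ is a non-zero real polynomial of degree at most $2$ in $n$ variables, then $P(x,f(x))$ does not vanish to infinite order at any point of $U$. For $f$ analytic and $U$ connected, this says just that the graph is not contained in a quadric.

Our main result is proved in Section \ref{count}.

\begin{theorem}\label{main}
Let $w\in C_c^\infty(U)$. There is $\kappa>0$ such that, for all $Q\geq2$ and $0<\delta<1/2$,
\[
N_w(Q,\delta)=\frac{2\widehat w(0)}{n}\delta Q^n+O\big(\delta Q^{n-\kappa}+Q^{n-1-\kappa}\big).
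\]
The number $\kappa$ and the implied constant depend only on $f$ and $w$.
\end{theorem}

\begin{remark}\emph{Our exponent $\kappa$ is small and we have not tried to optimise it. We prove nothing for $n=2,3$. For $n=3$ the statement would have to be modified, since a rational line on the surface already contributes $\gg Q^2$ points.}
\end{remark}

Two consequences are derived in Section \ref{apps}. The first concerns forms of any degree in as few as five variables.

\begin{theorem}[Small values of forms]\label{forms}
Let $G$ be an irreducible real form of degree $k\geq3$ in $d\geq5$ variables. Suppose that $G$ has a real zero at which $\det\nabla^2G\neq0$. Then there is $\kappa>0$ such that, for all large $X$, the inequality
\[
0<|G(v)|<|v|^{k-2-\kappa}
\]
has $\gg X^{d-2-\kappa}$ solutions $v\in\Z^d$ with $|v|\leq X$.
\end{theorem}

For the second, let $\mathcal{S}_n(\tau)$ be the set of $\xi\in\R^n$ such that $\max_i\|q\xi_i\|<q^{-\tau}$ for infinitely many $q\geq1$. For analytic $f$ and $1/n\leq\tau<1$, the formula below follows from [\textbf{\ref{B}}] and [\textbf{\ref{H}}].

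\begin{theorem}[Well approximable points]\label{dim}
Let $\Omega\subset U$ be a closed ball. There is $\tau_0>1$ such that for $1\leq\tau\leq\tau_0$ we have
\[
\dim_H\big\{x\in\Omega:(x,f(x))\in\mathcal{S}_n(\tau)\big\}=\frac{n+1}{\tau+1}-1.
\]
\end{theorem}

To prove Theorem \ref{main} we cut the hypersurface into patches of diameter $Q^{-3/4}$. On each patch it may be replaced by an osculating quadric, and we have to count small values of a quadratic form on a lattice in $\R^d$. Section \ref{quad} does this with a power saving, unless the lattice is very skew or the form is nearly proportional to an integral form with small coefficients. Sections \ref{latt} and \ref{osc} show that these two kinds of patches are rare. The moment bound of Section \ref{latt} also shows that rare patches carry few points.

Throughout, $|\cdot|$ is the Euclidean norm on vectors, matrices and exterior powers, and $e(t)=e^{2\pi it}$. The letter $\Omega$ denotes a compact subset of $U$. Implied constants may depend on $f$, $\Omega$ and $\varepsilon$.

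\section{Background on lattices}

\subsection{The height of a lattice}

All our lattices have covolume $1$. If $\Gamma$ is a subgroup of a lattice $\Lambda\subset\R^\ell$, let $\det\Gamma$ be its covolume in its own span. Define
\[
\alpha_i(\Lambda)=\max_{\operatorname{rank}\Gamma=i}\frac{1}{\det\Gamma}\qquad\text{and}\qquad\alpha(\Lambda)=\max_{0\leq i\leq\ell}\alpha_i(\Lambda),
\]
so that $\alpha_0=\alpha_\ell=1$. We use the following standard facts from the geometry of numbers (see [\textbf{\ref{C}}] and [\textbf{\ref{EMM}}]). The dual lattice satisfies $\alpha(\Lambda^*)=\alpha(\Lambda)$. Non-zero vectors of $\Lambda$ have length at least $1/\alpha(\Lambda)$, and $\Lambda$ has a basis of vectors of length $\ll\alpha(\Lambda)$. For $\rho\geq1$,
\begin{equation}\label{ball}
\alpha(\Lambda)\ll\#\{y\in\Lambda:|y|\leq\rho\}\ll\rho^\ell\alpha(\Lambda).
\end{equation}
Finally, any two primitive subgroups satisfy
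\begin{equation}\label{submod}
\det(\Gamma\cap\Gamma')\det(\Gamma+\Gamma')\leq\det\Gamma\,\det\Gamma'.
\end{equation}

\subsection{Preliminary lemmas}

The argument in the first lemma is that of Eskin, Margulis and Mozes [\textbf{\ref{EMM}}; Section 5].

\begin{lemma}\label{drift}
Let $\beta>0$ and $C_0,M\geq1$. Let $I$ be a cube and $K\geq2$ an integer, and form the cubes of generation $j$ by dividing each side of $I$ into $K^j$ equal parts. Let $g_0,g_1,\ldots:I\to\mathrm{SL}_\ell(\R)$ be continuous. Suppose that for every $j$, every cube $B$ of generation $j$ and every $x\in B$ we have $|g_{j+1}(x')g_j(x)^{-1}|\leq M$ for all $x'\in B$, and
\[
\frac{1}{\vol B}\int_B|g_{j+1}(x')\omega|^{-\beta}dx'\leq C_0|g_j(x)\omega|^{-\beta}
\]
for all non-zero $\omega\in\bigwedge^i\R^\ell$, $0<i<\ell$. Then for every lattice $\Delta$ and every $J\geq0$,
\[
\int_I\alpha\big(g_J(x)\Delta\big)^\beta dx\ll_{\ell,\beta,M}(C_0+1)^J\int_I\alpha\big(g_0(x)\Delta\big)^\beta dx.
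\]
\end{lemma}

\begin{proof}
Fix $x\in B$, and put $\Lambda=g_j(x)\Delta$ and $h=g_{j+1}(x')g_j(x)^{-1}$. Let $\Gamma_i\subset\Lambda$ attain $\alpha_i(\Lambda)$, and let $\omega_i$ be the wedge product of a basis of $\Gamma_i$. By \eqref{submod}, any other primitive subgroup $\Gamma$ of rank $i$ satisfies
\[
(\det\Gamma)^2\geq\det\Gamma\,\det\Gamma_i\geq\big(\alpha_{i-l}(\Lambda)\alpha_{i+l}(\Lambda)\big)^{-1}
\]
for some $l\geq1$. Hence, with $M_1$ depending only on $\ell$, $\beta$ and $M$,
\[
\alpha_i(h\Lambda)^\beta\leq|h\omega_i|^{-\beta}+M_1\max_{1\leq l\leq\min(i,\ell-i)}\big(\alpha_{i-l}(\Lambda)\alpha_{i+l}(\Lambda)\big)^{\beta/2}.
\]
Let $\Phi=\sum_{i=0}^{\ell}\eta^{i(\ell-i)}\alpha_i^\beta$ with $0<\eta<1$. Then $\eta^{i(\ell-i)}(\alpha_{i-l}\alpha_{i+l})^{\beta/2}\leq\eta^{l^2}\Phi$, and so
\[
\frac{1}{\vol B}\int_B\Phi\big(g_{j+1}(x')\Delta\big)dx'\leq(C_0+\ell M_1\eta)\,\Phi\big(g_j(x)\Delta\big).
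\]
We choose $\eta$ with $\ell M_1\eta\leq1$, integrate over $x\in B$, sum over $B$ and iterate. Since $\Phi\asymp_{\ell,\eta}\alpha^\beta$, the lemma follows.
\end{proof}

The next lemma goes back to Vinogradov.

\begin{lemma}\label{vino}
Let $0<8\eta\leq\sigma\leq1$ and $\sigma M\geq2$. Suppose that $\|j\vartheta\|\leq\eta$ for at least $\sigma M$ integers $j\in[1,M]$. Then $\|r\vartheta\|\leq32\eta/(\sigma^2M)$ for some integer $1\leq r\leq2/\sigma$.
\end{lemma}

\begin{proof}
Two of these integers differ by some $r\leq2/\sigma$, so $\lambda=\|r\vartheta\|\leq2\eta$. We may assume that $\lambda>0$. In a residue class modulo $r$, the numbers $j\vartheta$ advance modulo $1$ in steps of length $\lambda$. They make at most $M\lambda/r+2$ visits to $[-\eta,\eta]$, each of at most $4\eta/\lambda$ terms. Thus $\sigma M\leq4\eta M+8r\eta/\lambda$, which gives the claim.
\end{proof}

For a real symmetric $d\times d$ matrix $P$ we write
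\[
\psi_P(x)=v(x)^\top Pv(x),\qquad\text{where }v(x)=\big(1,x,f(x)\big).
\]
The hypothesis that the graph is nowhere quadric enters only through the following lemma.

\begin{lemma}\label{good}
There are $r_0,\gamma>0$ with the following properties. If $P\neq0$ and $B$ is a ball with centre in $\Omega$ and radius at most $r_0$, then for all $\eta>0$,
\[
\vol\Big\{x\in B:|\psi_P(x)|\leq\eta\sup_B|\psi_P|\Big\}\ll\eta^{\gamma}\vol B.
\]
If the radius equals $r_0$, then $\sup_B|\psi_P|\gg|P|$.
\end{lemma}

\begin{proof}
Kleinbock and Margulis [\textbf{\ref{KM}}; Proposition 3.4] proved the following. Suppose that the partial derivatives of orders $1,\ldots,l$ of a smooth map $\mathbf{g}:U\to\R^N$ span $\R^N$ at $x_0$. Then the displayed inequality holds with $\gamma=1/(ml)$, uniformly for all non-zero linear combinations of $1,g_1,\ldots,g_N$ and all balls in some neighbourhood of $x_0$.

Let $\mathbf{g}$ list the monomials of degrees $1$ and $2$ in $(x,f(x))$. Its derivatives span at every $x_0$, as otherwise some non-trivial combination of the $g_i-g_i(x_0)$ would vanish to infinite order there. The first claim now follows by compactness. For the second, $\sup_B|\psi_P|$ is a positive continuous function of the centre of $B$ and of $P$ on the sphere $|P|=1$.
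\end{proof}

\section{Moments of the height along the hypersurface}\label{latt}

We write $v=(q,\ba,b)$ and $y=(y_0,\by,y_\infty)$ for elements of $\R\times\R^m\times\R=\R^d$. For $T\geq1$ and $x\in U$, define $g_T(x)\in\mathrm{SL}_d(\R)$ by
\[
g_T(x)v=\Big(\frac qT,\ \ba-qx,\ T\big(b-qf(x)-\nabla f(x)\cdot(\ba-qx)\big)\Big),
\]
and let $\Lambda_T(x)=g_T(x)\Z^d$. Lattices of this kind were used to study rational points by Elkies [\textbf{\ref{E}}], Beresnevich [\textbf{\ref{B}}], and Beresnevich and Yang [\textbf{\ref{BY}}].

Let $H_x=\nabla^2f(x)$. We define the function $F$ and the non-singular symmetric matrix $S_x$ by
\[
F(v)=q\big(b-qf(\ba/q)\big)\qquad\text{and}\qquad\tfrac12y^\top S_xy=y_0y_\infty-\tfrac12\by^\top H_x\by.
\]
If $x\in\Omega$, $q>0$, $\ba/q$ is close to $x$ and $y=g_T(x)v$, then Taylor's theorem gives
\begin{equation}\label{taylor}
F(v)=\tfrac12y^\top S_xy+O\big(|\by|^3/q\big).
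\end{equation}
In particular, for $R\geq1$,
\begin{equation}\label{short}
q\asymp Q,\quad|x-\ba/q|\ll1/Q,\quad F(v)\ll R\qquad\Longrightarrow\qquad|g_Q(x)v|\ll R.
\end{equation}
Taylor's theorem also shows that for bounded $u\in\R^m$ and large $T$,
\begin{equation}\label{cocycle}
g_T(x+u/T)g_T(x)^{-1}=\big(I+O(1/T)\big)n_x(u),
\end{equation}
where
\[
n_x(u)y=\big(y_0,\ \by-y_0u,\ y_\infty-u^\top H_x\by+\tfrac12y_0u^\top H_xu\big).
\]
Let $a_K=\operatorname{diag}(K^{-1},1,\ldots,1,K)$, so that $g_{KT}=a_Kg_T$.

\begin{lemma}\label{wedge}
Uniformly for $K\geq1$, $x\in\Omega$ and non-zero $\omega\in\bigwedge^i\R^d$ with $0<i<d$, we have
\[
\int_{[-1,1]^m}|a_Kn_x(u)\omega|^{-3/2}du\ll|\omega|^{-3/2}.
\]
\end{lemma}

\begin{proof}
Let $|\omega|=1$. With $e_0$ and $e_\infty$ the first and last coordinate vectors, write
\[
\omega=e_0\wedge\omega_0+\omega_1+e_0\wedge e_\infty\wedge\omega_2+e_\infty\wedge\omega_3,\qquad\omega_j\in\textstyle\bigwedge\R^m.
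\]
The matrix $a_K$ multiplies these four orthogonal components by $K^{-1}$, $1$, $1$ and $K$. Let $\iota_u$ denote contraction with $H_xu$. The first three components of $n_x(u)\omega$ are given by
\[
\omega_0,\qquad\omega_1-u\wedge\omega_0\qquad\text{and}\qquad\omega_2-\iota_u\omega_0.
\]
There is a constant $c>0$ such that $|n_x(u)\omega|\geq2c$ throughout. If $|\omega_0|\leq c$, then $|a_Kn_x(u)\omega|\geq c$ and we are done.

Suppose that $|\omega_0|>c$, and consider the linear map $u\mapsto(u\wedge\omega_0,\iota_u\omega_0)$. If $u$ and $u'$ lie in its kernel, then
\[
(u^\top H_xu')\,\omega_0=\iota_{u'}(u\wedge\omega_0)+u\wedge\iota_{u'}\omega_0=0.
\]
So the kernel is totally isotropic for $H_x$ and has dimension at most $m/2$. As $m\geq3$, the map has rank at least $2$, and by compactness its second singular value is $\gg1$. Hence the set of $u\in[-1,1]^m$ with $|a_Kn_x(u)\omega|\leq\lambda$ has measure $O(\lambda^2)$ for every $\lambda>0$. This proves the lemma.
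\end{proof}

\begin{proposition}\label{moment}
For $T\geq1$ we have
\[
\int_\Omega\alpha\big(\Lambda_T(x)\big)^{3/2}dx\ll T^\varepsilon.
\]
\end{proposition}

\begin{proof}
Fix a large integer $K$. We may assume that $T=T_0K^J$ with $K^3\leq T_0\leq K^4$. Cover $\Omega$ by $O_K(1)$ cubes of side $1/T_0$ lying in a fixed compact subset of $U$. On each of them we apply Lemma \ref{drift} to the maps $g_{T_j}$, where $T_j=T_0K^j$. By \eqref{cocycle},
\[
g_{T_{j+1}}(x+u/T_j)g_{T_j}(x)^{-1}=\big(I+O(1/K)\big)a_Kn_x(u).
\]
So Lemma \ref{wedge} verifies the hypotheses with $\beta=3/2$ and with $C_0$ independent of $K$. The integral is therefore $\ll_K(C_0+1)^J$, which is at most $T^\varepsilon$ if $K$ is large enough.
\end{proof}

\section{Small values of a quadratic form}\label{quad}

In this section $S$ lies in a fixed compact set of non-singular symmetric $d\times d$ matrices, and $\Lambda$ is a lattice in $\R^d$. We call $(\Lambda,S)$ \emph{$(A,L)$-exceptional} if there is a symmetric matrix $P\neq0$ such that
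\[
y^\top Py'\in\Z\ \text{ for all }y,y'\in\Lambda,\qquad|P|\leq A\qquad\text{and}\qquad\dist(P,\R S)\leq1/L.
\]
The following is a variant of the effective results on the Oppenheim conjecture due to Bentkus and G\"otze [\textbf{\ref{BG}}] and to Buterus, G\"otze, Hille and Margulis [\textbf{\ref{BGHM}}]. We follow the method of the latter paper, and give the proof because we need to control the dependence on $\Lambda$.

\begin{proposition}\label{oppen}
There is $C_1=C_1(d)\geq1$ with the following property. Let $D$ be sufficiently large, $\alpha(\Lambda)\leq Y\leq D$ and $D^{C_1}\leq L^{1/4}$. Suppose that $(\Lambda,S)$ is not $(D^{C_1},L)$-exceptional. Let $R\geq1$, and let $W(y,\xi)$ be a smooth function on $\R^d\times\R$, supported in $|y|\ll1$, $|\xi|\leq R$, whose derivatives of orders $0,\ldots,4d+2$ are $O(R)$. Then
\[
\sum_{y\in\Lambda}W\Big(\frac yL,\tfrac12y^\top Sy\Big)=\int_{\R^d}W\Big(\frac yL,\tfrac12y^\top Sy\Big)dy+O\big(R^2YD^{-1/10}L^{d-2+\varepsilon}\big).
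\]
\end{proposition}

We first prove two estimates, under the hypotheses of the proposition, for the lattices
\[
\Delta_t=\big\{\big(h/L,\ L(k-tSh)\big):h\in\Lambda,\ k\in\Lambda^*\big\}\subset\R^{2d}.
\]

\subsection{Bounding $\alpha(\Delta_t)$ on average}

\begin{lemma}\label{avg}
For every interval $I$ of length $1$ we have $\int_I\alpha(\Delta_t)^{2/d}dt\ll YL^\varepsilon$.
\end{lemma}

\begin{proof}
Identify $\R^{2d}$ with the sum of $d$ copies of the standard representation of $\mathrm{SL}_2(\R)$ by means of $(h,k)\mapsto(h,S^{-1}k)$. This changes norms by bounded factors. Then $\Delta_t=b_{L^2}u_t(\Lambda\times\Lambda^*)$, where
\[
b_T=\begin{pmatrix}T^{-1/2}&0\\0&T^{1/2}\end{pmatrix}\qquad\text{and}\qquad u_t=\begin{pmatrix}1&0\\-t&1\end{pmatrix}.
\]
For non-zero $z\in\R^2$ and $K\geq1$ we have
\begin{equation}\label{sl2}
\int_{-1}^1|b_Ku_tz|^{-2}dt=\int_{-1}^1\frac{dt}{K^{-1}z_1^2+K(z_2-tz_1)^2}\ll|z|^{-2},
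\end{equation}
since the integral is at most $\pi/z_1^2$, and is at most $8/z_2^2$ if $|z_2|\geq2|z_1|$. Passing to the real or imaginary part gives the same bound for $z\in\mathbb{C}^2$.

Each $\bigwedge^i\R^{2d}$ is a direct sum of representations $\mathrm{Sym}^l\R^2$ with $l\leq d$. Any vector $\omega$ has a component of norm $\gg|\omega|$ in one of them. If $l=0$ this component is invariant. Otherwise it is a product of $l$ elements of $\mathbb{C}^2$, and the norm of such a product is comparable to the product of the norms. So \eqref{sl2} and H\"older's inequality give
\[
\int_{-1}^1|b_Ku_t\omega|^{-2/d}dt\ll|\omega|^{-2/d}
\]
uniformly in $K$.

We now apply Lemma \ref{drift} to $g_j(t)=b_{K^j}u_t$, noting that $g_{j+1}(t')g_j(t)^{-1}=b_Ku_{K^j(t'-t)}$. We take $K$ large in terms of $\varepsilon$, and $K^J\leq L^2<K^{J+1}$. By \eqref{ball}, the unit ball contains $O(Y^2)$ points of $u_t(\Lambda\times\Lambda^*)$, uniformly in $t$. Hence this lattice has height $O(Y^2)$, and the lemma follows because $4/d\leq1$.
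\end{proof}

\subsection{Bounding $\alpha(\Delta_t)$ pointwise}

\begin{lemma}\label{sup}
We have $\alpha(\Delta_t)\ll L^d$ for all $t$, and $\alpha(\Delta_t)\ll L^d/D$ for $L^{-3/2}\leq|t|\leq D$.
\end{lemma}

\begin{proof}
Let $\mathcal{H}$ be the set of $h\in\Lambda$ with $|h|\leq L$ and $\dist(tSh,\Lambda^*)\leq1/L$. Points of $\Lambda^*$ are more than $2/L$ apart, so \eqref{ball} gives $\alpha(\Delta_t)\ll\#\mathcal{H}$. Choose a basis $h_1,\ldots,h_d$ of $\Lambda$ with $|h_i|\ll D$. As $D\leq L$, we see that $\#\mathcal{H}\ll L^d$.

Suppose that $L^{-3/2}\leq|t|\leq D$ and $\#\mathcal{H}\geq L^d/D$. In what follows the exponents $O(1)$ depend only on $d$, and $C_1$ is chosen large in terms of them. By Cramer's rule, the coordinates of elements of $\mathcal{H}$ in our basis are at most $D^{O(1)}L$ in size. So for each $i$, some line parallel to $h_i$ contains at least $D^{-O(1)}L$ elements of $\mathcal{H}$. Taking differences, we find at least $D^{-O(1)}L$ positive integers $j\leq D^{O(1)}L$ with $\dist(jtSh_i,\Lambda^*)\leq2/L$. For these $j$ we have $\|jt\,h_l^\top Sh_i\|\ll D/L$ for all $l$.

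Apply Lemma \ref{vino} to each pair $(i,l)$ and multiply the resulting integers. This gives a positive integer $r\leq D^{O(1)}$ with
\[
\|rt\,h_l^\top Sh_i\|\leq D^{O(1)}L^{-2}\qquad\text{for all }i,l.
\]
Define the symmetric matrix $P$ by letting $h_l^\top Ph_i$ be the integer nearest to $rt\,h_l^\top Sh_i$. Then
\[
|P-rtS|\leq D^{O(1)}L^{-2}\leq L^{-7/4}\qquad\text{and}\qquad|P|\leq D^{C_1}.
\]
Moreover $P\neq0$, since $|rtS|\gg L^{-3/2}$. So $(\Lambda,S)$ is $(D^{C_1},L)$-exceptional, which is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{oppen}}

Let $W_t(y)=\int W(y,\xi)e(-t\xi)d\xi$. Its derivatives of orders $0,\ldots,4d$ are $\ll R^2(1+|t|)^{-2}$. By Fourier inversion, the error term in the proposition is $\int(\theta(t)-\theta_0(t))dt$, where
\[
\theta(t)=\sum_{y\in\Lambda}W_t\Big(\frac yL\Big)e\big(\tfrac12ty^\top Sy\big)
\]
and $\theta_0(t)$ is the corresponding integral over $\R^d$.

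If $|t|\leq L^{-3/2}$, then the derivatives of order $4d$ of $W_t(y)e(\frac12tL^2y^\top Sy)$ are $O(R^2L^{2d})$. Poisson summation gives
\[
\theta(t)-\theta_0(t)\ll R^2L^{3d}\sum_{0\ne k\in\Lambda^*}(L|k|)^{-4d}\ll R^2L^{-d}Y^{4d}\ll R^2.
\]
Stationary phase gives $\theta_0(t)\ll R^2|t|^{-d/2}$, so the integral of $\theta_0$ over $|t|>L^{-3/2}$ is $O(R^2L^{3(d-2)/4})$. Both contributions are acceptable.

It remains to bound the integral of $|\theta|$ over $|t|>L^{-3/2}$. By Weyl differencing, Poisson summation and \eqref{ball},
\begin{align*}
|\theta(t)|^2&\leq\sum_{h\in\Lambda}\bigg|\sum_{y\in\Lambda}W_t\Big(\frac{y+h}{L}\Big)\overline{W_t\Big(\frac yL\Big)}e\big(ty^\top Sh\big)\bigg|\\
&\ll\frac{R^4L^d}{(1+|t|)^4}\sum_{z\in\Delta_t}(1+|z|)^{-2d-1}\ll\frac{R^4L^d\alpha(\Delta_t)}{(1+|t|)^4}.
\end{align*}
We write $\alpha^{1/2}=\alpha^{1/2-2/d}\alpha^{2/d}$ and note that $1/2-2/d\geq1/10$, since $d\geq5$. Using Lemma \ref{sup} for the first factor and Lemma \ref{avg} for the second, we obtain
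\[
\int_{|t|>L^{-3/2}}|\theta(t)|dt\ll R^2YL^{d-2+\varepsilon}\big(D^{-1/10}+D^{-1}\big),
\]
where the two terms come from $|t|\leq D$ and $|t|>D$. This completes the proof.

\section{Exceptional osculating quadrics}\label{osc}

We now show that $S_x$ is rarely close to a multiple of an integral form. The proof uses the linearisation idea of Dani and Margulis [\textbf{\ref{DM}}]. We follow an approximating form until it begins to move away from the hypersurface, and show that no other form can occur in the meantime.

\begin{proposition}\label{rare}
Let $1\leq L\leq T$ and $A=L^{1/11}$. Let $\mathcal{E}$ be the set of $x\in\Omega$ such that $\alpha(\Lambda_T(x))\leq A$ and $(\Lambda_T(x),S_x)$ is $(A,L)$-exceptional. Then $\vol\mathcal{E}\ll L^{-\gamma/2}$, with $\gamma$ as in Lemma \ref{good}.
\end{proposition}

\begin{proof}
We may assume that $L$ is large. For a symmetric matrix $P$, put
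\[
P_x=\big(g_T(x)^{-1}\big)^\top Pg_T(x)^{-1}.
\]
To each $x\in\mathcal{E}$ we attach a symmetric matrix $P$ with coprime integer entries such that $|P_x|\leq A$ and $\dist(P_x,\R S_x)\leq1/L$. We have $g_T(x)v(x)=T^{-1}e_0$ and $e_0^\top S_xe_0=0$, so
\begin{equation}\label{tiny}
|\psi_P(x)|\leq L^{-1}T^{-2}.
\end{equation}

Let $z(u)=(1,u,\frac12u^\top H_xu)$. For $x\in\Omega$ and $|u|\leq2$ we have
\[
Tg_T(x)v(x+u/T)=z(u)+O(1/T).
\]
The quadratic forms vanishing at $z(u)$ for all $|u|\leq1$ are exactly the multiples of $S_x$. By compactness, it follows that for any symmetric $P$, any $x\in\Omega$ and $j\in\{1,2\}$,
\begin{equation}\label{equiv}
T^2\sup_{B(x,j/T)}|\psi_P|+\frac{|P_x|}{T}\asymp\dist(P_x,\R S_x)+\frac{|P_x|}{T}.
\end{equation}

Now fix $x\in\mathcal{E}$ and the matrix $P$ attached to it. By \eqref{equiv}, the supremum of $|\psi_P|$ on $B(x,2/T)$ is $O(AL^{-1}T^{-2})$. By Lemma \ref{good}, its supremum on $B(x,r_0)$ is $\gg1$. So there is a radius $\rho_x\in(2/T,r_0)$ with
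\begin{equation}\label{radius}
\sup_{B(x,\rho_x)}|\psi_P|=L^{-1/2}T^{-2}.
\end{equation}

Let $x'\in\mathcal{E}\cap B(x,\rho_x/2)$, and let $P'$ be attached to $x'$. We claim that $P'=\pm P$. Since $B(x',1/T)\subset B(x,\rho_x)$, \eqref{equiv} and \eqref{radius} give
\[
\dist(P_{x'},\R S_{x'})\ll L^{-1/2}+|P_{x'}|/T.
\]
If $|P_{x'}|\geq1$, then $P_{x'}/|P_{x'}|$ is close to the non-singular matrix $\pm S_{x'}/|S_{x'}|$, and hence
\[
|P_{x'}|^d\ll|\det P_{x'}|=|\det P_x|\leq A^d.
\]
So in all cases $|P_{x'}|\ll A$ and $\dist(P_{x'},\R S_{x'})\ll L^{-1/2}$. The same two bounds hold for $P'_{x'}$. Take a basis of $\Lambda_T(x')$ consisting of vectors of length $O(A)$. In this basis $P_{x'}$ and $P'_{x'}$ have integer Gram matrices $(p_{ij})$ and $(p'_{ij})$, and
\[
p_{ij}p'_{kl}-p_{kl}p'_{ij}\ll A^5L^{-1/2}=L^{-1/22}.
\]
These integers therefore vanish. Thus $P$ and $P'$ are proportional, which proves the claim.

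By \eqref{tiny} we now have $|\psi_P|\leq L^{-1}T^{-2}$ on $\mathcal{E}\cap B(x,\rho_x/2)$. So \eqref{radius} and Lemma \ref{good} yield
\[
\vol\big(\mathcal{E}\cap B(x,\rho_x/2)\big)\ll L^{-\gamma/2}\rho_x^m.
\]
By Vitali's covering lemma there are points $x_i\in\mathcal{E}$ such that the balls $B(x_i,\rho_{x_i}/10)$ are disjoint and the balls $B(x_i,\rho_{x_i}/2)$ cover $\mathcal{E}$. Summing over $i$ gives the proposition.
\end{proof}

\section{Counting rational points}\label{count}

For $w\in C^1(\R^m)$ supported in $\Omega$, write $\mathcal{N}(w)=\sup(|w|+|\nabla w|)$.

\subsection{The smoothed count}

\begin{proposition}\label{smooth}
There are $\kappa_0,C_2>0$, depending only on $f$ and $\Omega$, with the following property. Let $Q,R\geq1$, and let $\Psi$ be a smooth function supported in $[1/4,2]\times[-R,R]$ whose derivatives of orders $0,\ldots,4d+2$ are bounded by $R$. Then
\begin{align*}
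\sum_{v\in\Z^d}w\Big(\frac{\ba}{q}\Big)\Psi\Big(\frac qQ,F(v)\Big)=Q^m\widehat w(0)\iint s^{m-1}\Psi(s,\xi)\,ds\,d\xi\qquad&\\
{}+O\big(\mathcal{N}(w)R^{C_2}Q^{m-\kappa_0}\big).&
\end{align*}
\end{proposition}

\begin{proof}
Normalise so that $\mathcal{N}(w)=1$. The sum and the main term are trivially $O(R^2Q^{m+1})$, so we may assume that $Q$ is large and $R\leq Q^{1/10}$. Let $\Omega'\subset U$ be a compact neighbourhood of $\Omega$, and put
\[
L=Q^{1/4}\qquad\text{and}\qquad T=Q^{3/4}.
\]

For $x\in\Omega'$, let $\nu(x)$ be the number of $v\in\Z^d$ with $Q/4\leq q\leq2Q$, $|\ba/q-x|\leq1/T$ and $|F(v)|\leq2R$. By \eqref{short} and \eqref{ball},
\[
\nu(x)\ll R^dQ^m\int_{B(x,2/T)}\alpha\big(\Lambda_Q(x')\big)dx'.
\]
So Minkowski's inequality and Proposition \ref{moment} give
\begin{equation}\label{nu}
\bigg(\int_{\Omega'}\nu(x)^{3/2}dx\bigg)^{2/3}\ll R^dL^mQ^\varepsilon.
\end{equation}

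Fix a smooth function $\phi\geq0$ of mass $1$ supported in the unit ball of $\R^m$. We insert the identity
\[
1=T^m\int\phi\big(T(\ba/q-x)\big)dx
\]
into our sum. With $y=g_T(x)v$ we have $T(\ba/q-x)=\by/y_0$ and $q/Q=y_0/L$. On the support, $w(\ba/q)=w(x)+O(1/T)$, and the error in \eqref{taylor} is $O(L^3/Q)=O(1/L)$. Hence the sum equals
\begin{equation}\label{patch}
T^m\int_\Omega w(x)\mathcal{T}(x)dx+O\bigg(\frac{RT^m}{L}\int_{\Omega'}\nu(x)dx\bigg),
\end{equation}
where
\[
\mathcal{T}(x)=\sum_{y\in\Lambda_T(x)}\phi\Big(\frac{\by}{y_0}\Big)\Psi\Big(\frac{y_0}{L},\tfrac12y^\top S_xy\Big)\ll R\nu(x).
\]
The error term in \eqref{patch} is acceptable by \eqref{nu}.

The summand in $\mathcal{T}(x)$ vanishes unless $y_\infty\ll L$. So it equals $W(y/L,\frac12y^\top S_xy)$, where $W(y,\xi)=\phi(\by/y_0)\chi(y_\infty)\Psi(y_0,\xi)$ for a suitable fixed smooth cut-off $\chi$. Substituting $\xi=\frac12y^\top S_xy$ for $y_\infty$, we find that its integral over $\R^d$ is
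\[
\mathcal{I}=L^m\iint s^{m-1}\Psi(s,\xi)\,ds\,d\xi.
\]

Choose $D$ so that $D^{C_1}=L^{1/11}$, and let $Y=D^{1/20}$. Let $\mathcal{B}$ be the union of the set $\mathcal{E}$ in Proposition \ref{rare} and the set of $x\in\Omega$ with $\alpha(\Lambda_T(x))>Y$. By Propositions \ref{moment} and \ref{rare},
\[
\vol\mathcal{B}\ll Q^\varepsilon Y^{-3/2}+L^{-\gamma/2}\ll Q^{-c}
\]
for some $c>0$. If $x\in\Omega\setminus\mathcal{B}$, then Proposition \ref{oppen} gives
\[
\mathcal{T}(x)=\mathcal{I}+O\big(R^2D^{-1/20}L^{m+\varepsilon}\big).
\]
On the other hand, H\"older's inequality and \eqref{nu} give
\[
\int_{\mathcal{B}}\big(|\mathcal{T}(x)|+|\mathcal{I}|\big)dx\ll R^{d+1}L^mQ^{-c/3+\varepsilon}.
\]
We insert these estimates into \eqref{patch} and take $\varepsilon$ small. As $TL=Q$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By linearity we may assume that $w\geq0$. Let $N_w^*(Q,\delta)$ be the part of $N_w(Q,\delta)$ with $Q/2<q\leq Q$. It counts, with weight $w(\ba/q)$, the $v\in\Z^d$ for which $(q/Q,F(v))$ lies in
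\[
\mathcal{R}=\big\{(s,\xi):1/2<s\leq1,\ |\xi|<\delta Qs\big\}.
\]
Suppose that $\delta Q\leq Z$, where $Z$ is large. Then $\mathcal{R}$ has perimeter $O(Z)$. Smoothing at scale $Z^{-2}$, we obtain functions $\Psi^-\leq\mathbf{1}_{\mathcal{R}}\leq\Psi^+$ with $\iint(\Psi^+-\Psi^-)\ll1/Z$, to which Proposition \ref{smooth} applies with $R\ll Z^{8d+4}$.

Take $Z=Q^{\kappa_1}$, where $\kappa_1\in(0,1)$ is small in terms of $f$ and $\Omega$. We conclude that
\begin{equation}\label{dyadic}
N_w^*(Q,\delta)=(1-2^{-n})\frac{2\widehat w(0)}{n}\delta Q^n+O\big(\mathcal{N}(w)Q^{m-\kappa_1}\big)
\end{equation}
whenever $\delta\leq Q^{-1+\kappa_1}$, the case of bounded $Q$ being trivial. The condition on $\delta$ is preserved when $Q$ decreases. Summing over $Q,Q/2,Q/4,\ldots$ proves the theorem in this range.

For $\delta>Q^{-1+\kappa_1}$ we use \eqref{huang}, whose error term is then $O(\delta Q^{n-\kappa_1/2})$. In [\textbf{\ref{H}}] the map $\nabla f$ is assumed to be a diffeomorphism, and this can be arranged by a partition of unity. The proof is complete.

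\section{Applications}\label{apps}

\subsection{Proof of Theorem \ref{forms}}

Let $v_0$ be the given zero and let $H=\nabla^2G(v_0)$. By Euler's identity, $(k-1)\nabla G(v_0)=Hv_0\neq0$ and $v_0^\top Hv_0=0$. After permuting the coordinates and rescaling $v_0$, we may therefore assume that $v_0$ has first coordinate $1$ and that the last partial derivative of $G$ is non-zero at $v_0$. Near $v_0$, the equation $G(1,x,z)=0$ defines an analytic graph $z=f(x)$.

At $v_0$ the Hessian of $f$ is a non-zero multiple of the form induced by $H$ on $v_0^\perp/\R v_0$, where orthogonality refers to $H$. So it is non-singular. Since $G$ is irreducible and $v_0$ is a non-singular real zero, every form vanishing on the cone over the graph is divisible by $G$. As $k\geq3$, the graph is nowhere quadric.

Take a non-zero $w\geq0$ with small support. Let $\kappa<1$ be smaller than the exponent in Theorem \ref{main}, and put $Q=cX$ and $\delta=cQ^{-1-\kappa}$ with $c>0$ small. Then
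\[
N_w(Q,\delta)-N_w(Q,\delta/2)\gg X^{d-2-\kappa}.
\]
Each $v$ counted by this difference satisfies $q\leq|v|\ll q$ and
\[
0<|G(v)|\ll q^{k-1}\delta\leq cq^{k-2-\kappa},
\]
which proves the theorem.

\subsection{Proof of Theorem \ref{dim}}

Let $\kappa_1$ be as in \eqref{dyadic} for a compact neighbourhood of $\Omega$, and put $c=\kappa_1/(2n)$. We take $\tau=1+\theta$ with $0\leq\theta\leq c/4$. The claimed dimension is $s_0=(m-\theta)/(2+\theta)$, and $1<s_0\leq m/2$.

If $(x,f(x))\in\mathcal{S}_n(\tau)$, then for infinitely many $Q=2^j$ the point $x$ is within $O(Q^{-2-\theta})$ of some $\ba/q$ with $Q/2<q\leq Q$ and $\|qf(\ba/q)\|\ll Q^{-\tau}$. By \eqref{dyadic} there are $O(Q^{m-\theta})$ such points. So the dimension is at most $s_0$.

For the lower bound, fix $s\in(1,s_0)$ and a ball $B_0$ with $10B_0\subset\Omega$. Let $B\subset B_0$ be a ball of radius $\rho$, let $Q$ be large in terms of $B$ and $s$, and put $\delta=Q^{-\tau}/4$. Let $\mathcal{V}$ be the set of primitive $v\in\Z^d$ with
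\[
Q/2<q\leq Q,\quad\ba/q\in\tfrac12B,\quad|b-qf(\ba/q)|<\delta,\quad\alpha\big(\Lambda_Q(\ba/q)\big)\leq Q^{3c/4}.
\]
We claim that
\begin{equation}\label{many}
\#\mathcal{V}\gg\rho^mQ^{m-\theta},
\end{equation}
with an implied constant independent of $B$. To see this, apply \eqref{dyadic} to a bump function $0\leq w\leq1$ supported in $\frac12B$ with $\widehat w(0)\gg\rho^m$. The imprimitive vectors contribute at most $\sum_{2\leq j\leq Q}N_w^*(Q/j,\delta/j)$. By \eqref{dyadic} this is less than half of the main term, since $\sum_{j\geq2}j^{-n-1}<1/4$. By \eqref{ball}, \eqref{short}, \eqref{cocycle} and Proposition \ref{moment}, the vectors failing the last condition contribute
\[
\ll Q^m\int_{\{x\in\Omega\,:\,\alpha(\Lambda_Q(x))\gg Q^{3c/4}\}}\alpha\big(\Lambda_Q(x)\big)dx\ll Q^{m-3c/8+\varepsilon},
\]
which is negligible. This proves \eqref{many}.

Let $\mathcal{P}=\{\ba/q:v\in\mathcal{V}\}$. If two vectors in $\mathcal{V}$ give the same point, then $|b/q-b'/q'|<Q^{-2}$, so they are equal. Thus $\#\mathcal{P}=\#\mathcal{V}$, and distinct points of $\mathcal{P}$ are at least $Q^{-2}$ apart. A ball of radius $r\leq\rho$ contains
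\[
\ll\begin{cases}
1+rQ^2&\text{if }r\leq Q^{-8/5},\\
Q^{3c/4}(1+rQ)^m&\text{if }Q^{-8/5}\leq r\leq Q^{-c},\\
r^mQ^{m-\theta}&\text{if }r\geq Q^{-c}
\end{cases}
\]
points of $\mathcal{P}$. In the first case the points are collinear. Indeed, for any three vectors $(q,\ba)$, the $3\times3$ minors containing the first coordinate are integers of size $O(Q^3r^2)=o(1)$. In the second case we cover by balls of radius $1/Q$ and use \eqref{ball} and \eqref{short}. The third case is \eqref{dyadic} with $\mathcal{N}(w)\ll1/r$.

Put $r_Q=c'Q^{-2-\theta}$, where $c'>0$ is a small constant. For $r\geq r_Q$, the first two bounds are $o(r^sQ^{m-\theta})$ as $Q\to\infty$. This follows from $1<s<s_0$ in the first case and from $s\leq m/2$ in the second. Together with \eqref{many}, this shows that a ball of any radius $r\geq r_Q$ contains a proportion $O((r/\rho)^s)$ of $\mathcal{P}$, uniformly in $B$. We also have $\#\mathcal{P}\geq(\rho/r_Q)^s$.

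We now build a Cantor set $\mathcal{C}$ and a measure $\mu$ on it. Give $B_0$ mass equal to the $s$-th power of its radius. At each step, replace every ball $B$ by the disjoint closed balls of radius $r_Q$ centred at the points of $\mathcal{P}$, with $Q$ sufficiently large, and share the mass of $B$ equally among them. By induction, every ball of radius $\rho$ in the construction has mass at most $\rho^s$. If $c'$ is small enough, then $(x,f(x))\in\mathcal{S}_n(\tau)$ for all $x\in\mathcal{C}$.

The measure $\mu$ has no atoms. Let $E$ be a ball of radius $r$ containing at least two points of $\mathcal{C}$, and let $B$ be the smallest ball of the construction containing $E\cap\mathcal{C}$. Then $E$ meets two of the balls replacing $B$, so $r\geq r_Q$. Each of the balls that it meets has its centre in $2E$. Hence
\[
\mu(E)\ll\mu(B)(r/\rho)^s\leq r^s.
\]
The mass distribution principle gives $\dim_H\mathcal{C}\geq s$, and the theorem follows on letting $s\to s_0$.

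\section*{References}
\begin{enumerate}\small
\item\label{BG} V. Bentkus, F. G\"otze, \emph{Lattice point problems and distribution of values of quadratic forms}, Ann. of Math. 150 (1999), 977--1027.
\item\label{B} V. Beresnevich, \emph{Rational points near manifolds and metric Diophantine approximation}, Ann. of Math. 175 (2012), 187--235.
\item\label{BDV} V. Beresnevich, D. Dickinson, S. Velani, \emph{Diophantine approximation on planar curves and the distribution of rational points}, Ann. of Math. 166 (2007), 367--426.
\item\label{BY} V. Beresnevich, L. Yang, \emph{Khintchine's theorem and Diophantine approximation on manifolds}, Acta Math. 231 (2023), 1--30.
\item\label{BGHM} P. Buterus, F. G\"otze, T. Hille, G. Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. 227 (2022), 857--961.
\item\label{C} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.
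\item\label{DM} S. G. Dani, G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993), 91--137.
\item\label{E} N. D. Elkies, \emph{Rational points near curves and small nonzero $|x^3-y^2|$ via lattice reduction}, Lecture Notes in Comput. Sci. 1838 (2000), 33--63.
\item\label{EMM} A. Eskin, G. Margulis, S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998), 93--141.
\item\label{H} J.-J. Huang, \emph{The density of rational points near hypersurfaces}, Duke Math. J. 169 (2020), 2045--2077; arXiv:1711.01390.
\item\label{Hux} M. N. Huxley, \emph{The rational points close to a curve}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 21 (1994), 357--375.
\item\label{KM} D. Y. Kleinbock, G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998), 339--360.
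\item\label{S} A. Smith, \emph{Lattice points in thickened parabolas and rational points near hypersurfaces}, preprint.
\item\label{VV} R. C. Vaughan, S. Velani, \emph{Diophantine approximation on planar curves: the convergence theory}, Invent. Math. 166 (2006), 103--124.
\end{enumerate}

\end{document}
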